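\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\SSS}{\mathbb{S}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\zb}{{\bar z}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\Div}{div}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The Isoperimetric Problem in Berger Spheres]{The Isoperimetric Problem in Berger Spheres with Short Fibres: Consequences of Integrability for Stable Tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

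\begin{abstract}
We solve the isoperimetric problem in every Berger sphere obtained by shrinking the Hopf fibres, and in its quotients $L(p,1)$. The minimizers are bounded by rotational constant mean curvature (CMC) spheres up to a critical volume, and by Hopf tori from there to half the total volume. The main step is to show that a CMC torus of Morse index one is a Hopf torus. We enlarge the target of the Gauss map so that it becomes harmonic, and construct a complex frame which stays regular where the real frame degenerates. The first two flows of the associated loop group hierarchy then serve as test functions.
\end{abstract}

\maketitle

\section*{Introduction}

\subsection*{Motivation}
The simply connected homogeneous $3$-manifolds with a four-dimensional isometry group are the first spaces, after the space forms, in which one can hope to determine all isoperimetric regions. In the products $\mathbb{H}^2\times\R$ and $\SSS^2\times\R$ this was done by Hsiang and Hsiang \cite{HH} and by Pedrosa \cite{Ped}, with the help of reflections. The remaining spaces have no reflections. The Heisenberg space was settled only recently, by Espinar and Mira \cite{EM}, who showed that its closed stable constant mean curvature (CMC) surfaces are spheres.

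The compact members of the family are the Berger spheres $\SSS^3_\alpha$, in which the round metric is multiplied by $\alpha$ along the Hopf fibres. Torralbo and Urbano \cite{TU} proved that the isoperimetric surfaces are rotational spheres when $1/3\le\alpha<1$. For $\alpha<1/3$ they found stable Hopf tori, compared these numerically with the spheres, and left the problem open. For small $\alpha$ the tori do better than the spheres at some volumes. One therefore cannot exclude positive genus, and has to single out the Hopf tori among all CMC tori.

Our approach comes from the loop group theory of CMC surfaces \cite{PS,DPW}, which rests on the harmonicity of the Gauss map. When Brander, Rossman and Schmitt \cite{BRS} carried that theory to Minkowski space, they found that the real frame exists only on an open set. Their remedy was to enlarge the group and to work from the complex frame, which remains regular where the real one breaks down. Our construction has similar features, although we do not need their factorization theorem. Here the enlargement is from $SO_3$ to $SO_4$. The Gauss map becomes a harmonic map into the unit $3$-sphere of the space of Killing fields, a special case of a construction of Bittencourt and Ripoll \cite{BR}. Its real adapted frame exists only where it is an immersion, but on a torus we find an explicit complex frame defined everywhere.

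The larger group also brings a second commuting flow, and this makes the argument work. The closest earlier results are the theorem of Ritor\'e and Ros \cite{RR} that stable CMC tori in space forms are flat, and that of Montiel and Ros \cite{MR} on minimal tori in $\SSS^3$ immersed by first eigenfunctions. Our harmonic map is not conformal and need not lie in a $2$-sphere, so neither applies directly.

\subsection*{Results}
Fix $0<\alpha<1$ and an integer $p\ge1$. Let $M=\SSS^3_\alpha/\Z_p$, where $\Z_p$ acts along the Hopf fibres. The Berger sphere itself is the case $p=1$. We scale the metric so that the Hopf map $\Pi:M\to\SSS^2$ is a Riemannian submersion onto the unit sphere. The fibres then have length $\ell=4\pi\sqrt\alpha/p$, and $M$ has volume $2m$, where $m=2\pi\ell$. A \emph{Hopf tube} is the preimage under $\Pi$ of a round disc, and its boundary is a \emph{Hopf torus}.

\begin{maintheorem}\label{thmA}
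The boundary of every isoperimetric region in $M$ is a rotational CMC sphere or a Hopf torus. More precisely, there is $V_*\in(0,m]$ such that the isoperimetric regions of volume $V\le m$ are as follows, up to isometries and complements.
\begin{enumerate}
\item For $V<V_*$ there is exactly one, a ball bounded by a rotational CMC sphere.
\item For $V>V_*$ there is exactly one, a Hopf tube.
\item For $V=V_*$ there is one such ball, together with the Hopf tube if it has the same boundary area. It does so whenever $V_*<m$.
\end{enumerate}
If $\alpha<p^2/\pi^2$, then $V_*<m$.
\end{maintheorem}

The number $V_*$ is the first volume at which the two explicit profiles of Section \ref{sec:models} meet, or $m$ if they do not meet earlier. We do not treat $\alpha>1$, where the inner product that we use on Killing fields becomes indefinite.

In Section \ref{sec:frame} we construct the Gauss map, its complex frame and the loop of flat connections. In Section \ref{sec:tori} we use them to prove Theorem \ref{thm:tori}, that every immersed CMC torus of index one covers a Hopf torus. In Section \ref{sec:models} we compute the profiles of the two model families and compare $M$ with a Riemannian product. In Section \ref{sec:iso} we exclude minimizers of higher genus and prove Theorem \ref{thmA}.

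\section{The Gauss map and its complex frame}\label{sec:frame}

\subsection{Notation and definitions}
Let $\kappa$ be the curvature of the base, $\tau>0$ the bundle curvature and $\xi$ the unit Killing field tangent to the fibres. Then $\alpha=4\tau^2/\kappa$, so $\varepsilon:=\kappa-4\tau^2$ is positive. For a suitable orientation the connection and curvature of $M$ satisfy (see \cite{Dan})
\begin{equation}\label{ambient}
\bar\nabla_X\xi=\tau X\times\xi,\qquad
\bar R(X,Y)Z=-\big(\tau^2X\times Y+\varepsilon\ip{X\times Y}{\xi}\xi\big)\times Z,
\end{equation}
where $\bar R(X,Y)=[\bar\nabla_X,\bar\nabla_Y]-\bar\nabla_{[X,Y]}$. The Killing fields form a four-dimensional Lie algebra $\g\cong\mathfrak{u}_2$, in which $\xi$ is central.

Let $\Sigma$ be a closed connected oriented surface immersed in $M$ with constant mean curvature $H$. Such a surface is real analytic. Denote the unit normal by $N$, and put
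\[
SX=-\bar\nabla_XN,\qquad JX=N\times X,\qquad \xi=T+\nu N,
\]
with $T$ tangent to $\Sigma$. Then $\operatorname{tr}S=2H$, so $JS+SJ=2HJ$. From \eqref{ambient},
\begin{equation}\label{Tnu}
\nabla_XT=\nu(SX-\tau JX),\qquad d\nu(X)=-\ip{SX-\tau JX}{T}.
\end{equation}
The Jacobi operator is $\Delta+P$, and the index form is $Q(f)=\int_\Sigma|\nabla f|^2-Pf^2$. Here, by the Gauss equation,
\begin{equation}\label{potential}
P=|S|^2+\Ric(N)=|S|^2+2\tau^2+\varepsilon(1-\nu^2)=4H^2+\kappa+\varepsilon\nu^2-2K.
\end{equation}
In particular $P>0$ and $Q(1)<0$.

We say that $\Sigma$ has \emph{index one} if $Q$ is negative definite on no two-dimensional space. This holds if $\Sigma$ is \emph{stable}, meaning that $Q(f)\ge0$ whenever $\int f=0$. If $\Sigma$ has index one, then
\begin{equation}\label{indexone}
\int_\Sigma Pf=0\quad\Longrightarrow\quad Q(f)\ge0,\ \text{ with equality only if }(\Delta+P)f=0.
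\end{equation}
Indeed, such an $f$ is $Q$-orthogonal to the constants. In the case of equality, $(\Delta+P)f$ is a constant multiple of $P$, and integration shows that the constant is zero.

For the rest of this section, and in Section \ref{sec:tori}, we rescale the metric so that $\varepsilon=1$.

\subsection{The Gauss map}
\begin{lemma}\label{lem:killing}
For each $Y\in\g$ there is a function $\rho_Y$ on $M$ such that
\[
\bar\nabla_XY=(\tau Y+\rho_Y\xi)\times X,\qquad d\rho_Y(X)=-\ip{\xi\times X}{Y}.
\]
Consequently $|Y|^2+\rho_Y^2$ is constant.
\end{lemma}

\begin{proof}
Write $\bar\nabla_XY=Z\times X$. Since $\bar\nabla_\xi Y=\bar\nabla_Y\xi=\tau Y\times\xi$, we have $Z=\tau Y+\rho_Y\xi$ for some function $\rho_Y$. Differentiating,
\[
\bar\nabla_XZ=-\tau^2X\times Y+d\rho_Y(X)\,\xi.
\]
Killing fields satisfy $(\bar\nabla_XZ)\times X'=\bar R(X,Y)X'$. Comparison with \eqref{ambient} gives $d\rho_Y$, and the last claim follows by differentiation.
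\end{proof}

We give $\g$ the Euclidean inner product $Y\cdot Y=|Y|^2+\rho_Y^2$, extended bilinearly to $\g\otimes\C$. At each point $x\in M$, the map $Y\mapsto(Y(x),\rho_Y(x))$ is an isometry of $\g$ onto $T_xM\oplus\R$. Its inverse turns an arbitrary vector field $Y$ into a $\g$-valued function, corresponding to $(Y,0)$. Let $E:M\to\g$ be the function corresponding to $(0,1)$. Taking inner products with fixed elements of $\g$ and using Lemma \ref{lem:killing}, we find
\begin{equation}\label{flatD}
dY(X)=\bar\nabla_XY+\tau X\times Y+\ip{\xi\times X}{Y}E,\qquad dE(X)=X\times\xi.
\end{equation}
In particular $\hat\xi:=\xi-2\tau E$ is constant.

The \emph{Gauss map} $\Phi:\Sigma\to\SSS^3\subset\g$ is the normal $N$, regarded as a $\g$-valued function. Its coordinates $\Phi\cdot Y=\ip{N}{Y}$, for $Y\in\g$, are Jacobi fields. Hence $\Delta\Phi+P\Phi=0$, and $\Phi$ is harmonic (compare \cite{BR}). Note that $\nu=\Phi\cdot\hat\xi$ is one of the coordinates. By \eqref{flatD},
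\begin{equation}\label{dPhi}
d\Phi(X)=-SX-\tau JX+\ip{JT}{X}E.
\end{equation}

The next proposition records what is special about $\Phi$ among harmonic maps into $\SSS^3$. Let $z=x+iy$ be a conformal coordinate, with $J\partial_z=i\partial_z$.

\begin{proposition}\label{prop:C}
Define
\[
C=\frac{T+iJT}{2(\tau-iH)}-E,\qquad v=\frac{\nu}{\tau-iH}.
\]
Then $C\cdot C=1$, $C\cdot\Phi=C\cdot\Phi_z=0$, and
\begin{equation}\label{dC}
C_z=-v\,\Phi_z,\qquad C_\zb=-v_\zb\,\Phi.
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{flatD} and \eqref{Tnu},
\begin{align*}
d(JT)(X)&=\nu(JS+\tau)X+\ip{(\tau-JS)X}{T}N+\nu\ip{X}{T}E,\\
dE(X)&=-\nu JX+\ip{JX}{T}N.
\end{align*}
Put $\Xi=JT+2HE$. Using $JS+SJ=2HJ$, we obtain
\begin{align*}
d\Xi(X)&=\nu(\tau-SJ)X+\ip{(\tau+SJ)X}{T}N+\nu\ip{X}{T}E\\
&=\nu\,d\Phi(JX)-d\nu(JX)\,\Phi.
\end{align*}
Thus $\Xi_z=i(\nu\Phi_z-\nu_z\Phi)$, and $\Xi_\zb$ is its conjugate. Since
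\[
-2(\tau-iH)\,C=\nu\Phi-i\,\Xi-\hat\xi,
\]
we get \eqref{dC}. The relations $C\cdot C=1$ and $C\cdot\Phi=0$ are immediate, and $C\cdot\Phi_z=-C_z\cdot\Phi=0$.
\end{proof}

\subsection{The complex frame of a torus and the loop formulation}
Because $\Phi$ is harmonic, $(\Phi_z\cdot\Phi_z)\,dz^2$ is holomorphic. With $t=\ip{T}{\partial_z}$, equation \eqref{dPhi} gives
\[
\Phi_z\cdot\Phi_z=2(H+i\tau)\ip{S\partial_z}{\partial_z}-t^2,
\]
so this is the differential of Abresch and Rosenberg \cite{AR}.

Suppose that it vanishes identically. Then \eqref{Tnu} becomes
\[
\nu_z=-\frac{4H^2+4\tau^2+|T|^2}{4(H+i\tau)}\,t,
\]
so $T$ vanishes at the critical points of $\nu$. At every zero of $T$ we have $S=H$ and $\nabla T=\pm(H-\tau J)$, so the zero has index $+1$. Hence $\Sigma$ has positive Euler characteristic.

From now until the end of Section \ref{sec:tori}, $\Sigma$ is a torus. The differential is then nowhere zero, and we can write $\Sigma=\C/\Lambda$ with a coordinate $z$ such that
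\[
\Phi_z\cdot\Phi_z=1.
\]
Set $U=\Phi_z\cdot\Phi_\zb$ and $\LL=\partial_z\partial_\zb+U$. Then $\LL\Phi=0$, $P\,dA=4U\,dx\,dy$ and $Q(f)=-4\int f\LL f$. Integrals over the torus are henceforth taken with respect to $dx\,dy$.

The vectors $\Phi$, $\Phi_z$, $C$ are orthonormal at every point. Complete them to a frame $F=(\Phi,\Phi_z,C,D):\Sigma\to SO_4\C$, and define
\[
w=\Phi_{zz}\cdot D,\qquad \sigma=\tfrac12(v^2+w^2),\qquad j=vw_\zb-wv_\zb.
\]

\begin{proposition}\label{prop:frame}
In addition to \eqref{dC} and $\Phi_{z\zb}=-U\Phi$, the frame satisfies
\begin{equation}\label{frame}
\begin{aligned}
\Phi_{zz}&=-\Phi+vC+wD,&\qquad D_z&=-w\,\Phi_z,\\
\Phi_\zb&=U\Phi_z+v_\zb C+w_\zb D,& D_\zb&=-w_\zb\,\Phi.
\end{aligned}
\end{equation}
Moreover $j=\det(\Phi,\Phi_z,\Phi_{zz},\Phi_\zb)$, and
\begin{equation}\label{compat}
\LL v=\LL w=0,\qquad U_z=\sigma_\zb.
\end{equation}
\end{proposition}

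\begin{proof}
The matrix $F^{-1}dF$ is skew-symmetric. This gives \eqref{frame}, with $w_\zb$ replaced for the moment by $\Phi_\zb\cdot D$. The two agree, because
\[
w_\zb=-(U\Phi)_z\cdot D+\Phi_{zz}\cdot D_\zb=\Phi_\zb\cdot D.
\]
Differentiating again, $w_{z\zb}=\Phi_\zb\cdot D_z=-Uw$. The function $v$ is a multiple of a coordinate of $\Phi$, so $\LL v=0$. Finally $U_z=\Phi_{zz}\cdot\Phi_\zb=\sigma_\zb$, and the determinant is read off from \eqref{frame}.
\end{proof}

\begin{remark}\label{rem:loop}
The form $F^{-1}dF$ is the value at $\lambda=1$ of the loop of connections
\[
\begin{pmatrix}0&-\lambda^{-1}&0&0\\ \lambda^{-1}&0&-v&-w\\0&v&0&0\\0&w&0&0\end{pmatrix}dz
+\lambda\begin{pmatrix}0&-U&-v_\zb&-w_\zb\\U&0&0&0\\v_\zb&0&0&0\\w_\zb&0&0&0\end{pmatrix}d\zb,
\]
and \eqref{compat} says that these are flat for all $\lambda\in\C\setminus\{0\}$. The real frame adapted to $\Phi$ breaks down where $U=1$, whereas $F$ is regular and doubly periodic. This allows us to integrate by parts freely.

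In $\mathfrak{so}_4$, the coefficient of $\lambda^{-1}$ has a two-dimensional centralizer, spanned by the rotations of the planes $(\Phi,\Phi_z)$ and $(C,D)$. They generate commuting flows, as in \cite{PS,Hit}. The first rotation, multiplied by $\lambda^{-1}$, gives the translation $\Phi_z$. The second, multiplied by $\lambda^{-2}$, gives the field $W$ below, whose properties we check directly.
\end{remark}

\section{Tori of index one}\label{sec:tori}

\begin{theorem}\label{thm:tori}
Let $\Sigma$ be an immersed CMC torus of index one in $M$. Then $\nu\equiv0$, and $\Sigma$ covers a Hopf torus.
\end{theorem}

Most of the work is to show that $j\equiv0$. If this fails, the index condition gives a linear relation between the two flows. Two integral identities then impose opposite inequalities on its coefficients.

\subsection{The two flows as test functions}
Define $W=vD-wC$. By \eqref{dC} and \eqref{frame},
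\begin{equation}\label{dW}
W_z=v_zD-w_zC,\qquad W_\zb=v_\zb D-w_\zb C-j\,\Phi.
\end{equation}
Differentiating once more, and also differentiating $\LL\Phi=0$, we find
\begin{equation}\label{LW}
\LL W=-j_z\,\Phi,\qquad \LL\Phi_z=-U_z\,\Phi.
\end{equation}
If $j\not\equiv0$, then $\Phi$ lies in no hyperplane of $\g$, because $j$ is the determinant in Proposition \ref{prop:frame}.

\begin{lemma}\label{lem:relation}
Suppose that $\Sigma$ has index one, that $j\not\equiv0$, and that the functions $U_x$, $U_y$ are linearly independent. Then
\begin{equation}\label{relation}
j_z=aU_z+bU_\zb\qquad\text{for some } a,b\in\C.
\end{equation}
\end{lemma}

\begin{proof}
For $Z:\Sigma\to\g$, let $Q(Z)$ be the sum of $Q$ over the four components of $Z$. Call $\int UZ/\int U$ the \emph{mean} of $Z$. Let $\mathcal M$ be the symmetric matrix $\int U\,\Phi\otimes\Phi/\int U$. It is positive definite with trace $1$, so at most two of its eigenvalues are $\ge1/3$. The eigenvectors with eigenvalue $<1/3$ therefore span a subspace $\g_-$ of dimension at least two.

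For $Y\in\g$, consider the conformal field $X_Y=Y-(Y\cdot\Phi)\Phi$, as in \cite{Leu}. Its mean is $(1-\mathcal M)Y$. Since $Y\cdot\Phi$ is a Jacobi field,
\[
Q(X_Y)=4\int U\big(3(Y\cdot\Phi)^2-Y\cdot Y\big),
\]
which is negative for $0\ne Y\in\g_-$.

For $(c_1,c_2)\in\C^2$ put $Z=\operatorname{Re}(c_1\Phi_z+c_2W)$. Then $Z\cdot\Phi=0$, and by \eqref{LW},
\[
\LL Z=-\operatorname{Re}(c_1U_z+c_2j_z)\,\Phi.
\]
Hence $Q(Z)=0$, and $Z$ is $Q$-orthogonal to every $X_Y$.

The pairs $(c_1,c_2)$ for which the mean of $Z$ lies in $\g_-$ form a real subspace $\mathcal N\subset\C^2$ of dimension at least two. For such a pair, choose $Y\in\g_-$ so that $Z-X_Y$ has mean zero. By \eqref{indexone},
\[
0\le Q(Z-X_Y)=Q(X_Y),
\]
so $Y=0$. The equality case of \eqref{indexone} now gives $\LL Z=0$. Thus $\operatorname{Re}(c_1U_z+c_2j_z)=0$ for all $(c_1,c_2)\in\mathcal N$.

Since $U_x$ and $U_y$ are independent, $\mathcal N$ meets $\{c_2=0\}$ only at the origin. It therefore contains pairs with $c_2=1$ and with $c_2=i$, and \eqref{relation} follows.
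\end{proof}

\subsection{A rigidity lemma}
\begin{lemma}\label{lem:rigid}
Suppose that $j\not\equiv0$. Let $Z$ be a complex linear combination of $W$, $\Phi_z$ and $\Phi_\zb$ with $\LL Z=0$. Then $Z=\Omega\Phi$ for a constant skew-symmetric matrix $\Omega$.
\end{lemma}

\begin{proof}
For $\partial,\partial'\in\{1,\partial_z,\partial_\zb,\partial_z^2\}$ write
\[
B(\partial,\partial')=\partial\Phi\cdot\partial'Z+\partial'\Phi\cdot\partial Z.
\]
We claim that all ten of these functions vanish. From \eqref{frame}, \eqref{dW} and $\Phi_z\cdot\Phi_z=1$ we have
\[
B(1,1)=B(\partial_z,\partial_z)=B(\partial_\zb,\partial_\zb)=0.
\]
Now differentiate, using $\LL\Phi=\LL Z=0$.
\begin{itemize}
\item The derivatives of $B(1,1)$ give $B(1,\partial_z)=B(1,\partial_\zb)=0$.
\item The derivatives of $B(1,\partial_z)$ give $B(\partial_z,\partial_\zb)=B(1,\partial_z^2)=0$.
\item The $z$-derivatives of $B(\partial_z,\partial_z)$ and $B(\partial_z,\partial_\zb)$ give $B(\partial_z,\partial_z^2)=B(\partial_\zb,\partial_z^2)=0$.
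\end{itemize}
The remaining function is holomorphic, and hence constant, because
\[
\partial_\zb B(\partial_z^2,\partial_z^2)=-2U_zB(1,\partial_z^2)-2UB(\partial_z,\partial_z^2)=0.
\]
Its integral vanishes, since it is a linear combination of
\[
\Phi_{zz}\cdot W_{zz}=(wv_z-vw_z)_z,\qquad \Phi_{zz}\cdot\Phi_{zzz}=\sigma_z,\qquad \Phi_{zz}\cdot\Phi_{zz\zb}=\sigma_\zb.
\]
This proves the claim.

On an open set where $j\ne0$, let $\Omega$ map the basis $\Phi,\Phi_z,\Phi_\zb,\Phi_{zz}$ to $Z,Z_z,Z_\zb,Z_{zz}$. It is skew-symmetric by the claim. Differentiating its definition, we see that $\Omega_z$ annihilates $\Phi,\Phi_z,\Phi_\zb$, and that $\Omega_\zb$ annihilates $\Phi,\Phi_z,\Phi_{zz}$. A skew-symmetric matrix has even rank, so $\Omega_z=\Omega_\zb=0$. Thus $Z=\Omega\Phi$ on an open set with $\Omega$ constant, and by analyticity this holds everywhere.
\end{proof}

\subsection{Vanishing integrals}
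We now use the fact that the coefficient $v$ of the frame is also a coordinate of $\Phi$. Namely, $v=\Phi\cdot e$ for the constant vector $e=\hat\xi/(\tau-iH)$.

\begin{lemma}\label{lem:periods}
On every CMC torus in $M$,
\begin{enumerate}
\item $\int\nu_x\Phi=\int\nu_y\Phi=0$;
\item $\int j=\int j\sigma=0$;
\item $\int v_\zb\,(W\cdot e)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Item (1) follows by integrating $C_\zb=-v_\zb\Phi$, since $\nu$ and $\Phi$ are real.

Put $\gamma=C\cdot e-1$ and $\delta=D\cdot e$. Taking the inner product of \eqref{dC} with $e$ shows that $\gamma=k-v^2/2$ for a constant $k$. Doing the same with \eqref{frame} gives
\begin{equation}\label{scalar}
\begin{aligned}
\delta_z&=-wv_z,&\qquad v_{zz}&=v\gamma+w\delta,\\
\delta_\zb&=-vw_\zb,& 0&=Uv_z+\gamma v_\zb+\delta w_\zb.
\end{aligned}
\end{equation}
From the formula for $\delta_\zb$ we get $\int vw_\zb=0$ and $\int\delta vv_\zb=\frac12\int v^3w_\zb$. By \eqref{scalar} and \eqref{compat},
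\[
(U\delta-v_zw_\zb)_z=\delta vv_\zb-\gamma vw_\zb,
\]
and the integral of the right hand side is $\int v^3w_\zb$. Hence, integrating by parts where necessary,
\begin{equation}\label{zero}
\int vw_\zb=\int wv_\zb=\int v^3w_\zb=\int v^2wv_\zb=\int\delta vv_\zb=0.
\end{equation}
This gives $\int j=0$. It also gives item (3), because $W\cdot e=v\delta-w(\gamma+1)$.

Next, by \eqref{scalar}, \eqref{zero} and $\LL w=0$,
\[
\int\delta ww_\zb=-\int Uwv_z=\int w_{z\zb}v_z=-\int w_\zb v_{zz}=-\int\delta ww_\zb.
\]
So this integral is zero. Therefore
\[
\int vw^2w_\zb=-\int w^2\delta_\zb=2\int\delta ww_\zb=0,
\]
and then also $\int w^3v_\zb=0$. Together with \eqref{zero}, this shows that each of the four terms of $2j\sigma=(vw_\zb-wv_\zb)(v^2+w^2)$ has integral zero.
\end{proof}

\subsection{Proof of Theorem \ref{thm:tori}}
\emph{Step 1: if $j\not\equiv0$, then $U_x$ and $U_y$ are independent.} Suppose that $\partial U=0$ for a non-zero constant real vector field $\partial$. Then $\LL(\partial\Phi)=0$. By Lemma \ref{lem:rigid}, $\partial\Phi=\Omega\Phi$, and we may take $\Omega$ real. Thus $\partial\nu$ is a coordinate of $\Phi$, and Lemma \ref{lem:periods}(1) gives $\int(\partial\nu)^2=0$. As $\Phi$ lies in no hyperplane, $\Omega\hat\xi=0$.

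The kernel of $\Omega$ has even dimension. So there is a second coordinate $f$ of $\Phi$, independent of $\nu$, with $\partial f=0$. Let $\partial'$ be a non-zero constant field orthogonal to $\partial$. Then $\nu$ and $f$ are independent solutions of the same second order ordinary differential equation, so $f\partial'\nu-\nu\partial'f$ is a non-zero constant. Its integral is $2\int f\partial'\nu$, which vanishes by Lemma \ref{lem:periods}(1). This is a contradiction.

\emph{Step 2: $j\equiv0$.} Suppose not. By Step 1 and Lemma \ref{lem:relation}, the relation \eqref{relation} holds. Let $U_0$ and $\sigma_0$ be $U$ and $\sigma$ minus their averages. Since $U_\zb=\bar\sigma_z$ and $\int j=0$, the relation integrates to
\[
j=aU_0+b\bar\sigma_0.
\]
In particular $(a,b)\ne(0,0)$. Lemma \ref{lem:periods}(2) gives
\[
a\int U_0\sigma_0+b\int|\sigma_0|^2=0.
\]
By $\sigma_\zb=U_z$, the Fourier coefficients of $\sigma_0$ and $U_0$ have the same moduli, so $\int|\sigma_0|^2=\int U_0^2>0$. The function $\sigma_0$ is not a constant multiple of $U_0$, because $U_z$ and $U_\zb$ are independent. The Cauchy--Schwarz inequality is therefore strict, and we obtain
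\[
|b|<|a|.
\]

On the other hand, $Z=W-a\Phi_z-b\Phi_\zb$ satisfies $\LL Z=0$. By Lemma \ref{lem:rigid}, $Z=\Omega\Phi$, and so $\int v_\zb Z=0$ by Lemma \ref{lem:periods}(1). Take the inner product with $e$ and use Lemma \ref{lem:periods}(3). Since $v$ is a constant multiple of $\nu$, the result is
\[
a\int|\nu_z|^2+b\int\nu_\zb^2=0.
\]
Here $\nu$ is a non-zero Jacobi field, so it is not constant. Hence $|a|\le|b|$, a contradiction.

\emph{Step 3: $\Phi_y\equiv0$.} This step is the argument of Ritor\'e and Ros \cite{RR}. We have $\Phi_x\cdot\Phi_y=0$ and $|\Phi_x|^2-|\Phi_y|^2=4$. Suppose that $\Phi_y\not\equiv0$. Where $\Phi_y\ne0$, the map $\Phi$ is an immersion, and it is totally geodesic because $j=0$ and $\Phi_{z\zb}=-U\Phi$. By analyticity, $\Phi$ takes values in a great $2$-sphere.

We can therefore write $\Phi_x=2\cosh u\,e_1$ and $\Phi_y=2\sinh u\,e_2$ on all of $\Sigma$, where $(e_1,e_2)$ is a positive orthonormal frame of that sphere and $u\not\equiv0$. Then $U=\cosh2u$, and the Gauss equation is
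\[
u_{z\zb}+\sinh u\cosh u=0.
\]
Integration shows that $u$ changes sign. Moreover
\[
\LL(\sinh u)=\sinh u\,\big(|u_z|^2+\sinh^2u\big).
\]
So $Q$ is negative on both the positive and the negative part of $\sinh u$. These are $Q$-orthogonal, which contradicts index one.

\emph{Step 4.} We now have $U=1$ and $\Phi=Y_1\cos2x+Y_2\sin2x$, with $Y_1,Y_2\in\g$ orthonormal. Thus $\nu_x$ is a coordinate of $\Phi$, and Lemma \ref{lem:periods}(1) gives $\nu_x=0$. Since also $\nu_y=0$ and $\LL\nu=0$, we get $\nu\equiv0$. So $\Sigma$ covers the preimage of a closed curve of constant geodesic curvature in the base, which is a circle. \qed

\section{Rotational spheres, Hopf tori and the product}\label{sec:models}

We return to the normalization $\kappa=1$, so that $\varepsilon=1-\alpha$. Let $I:(0,2m)\to\R$ be the isoperimetric profile of $M$. The Hopf tube over a disc of radius $r$ has volume $m(1-\cos r)$ and boundary area $m\sin r$. Hence
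\[
I(V)\le I_T(V):=\sqrt{V(2m-V)}.
\]

\subsection{The rotational spheres}
By \cite{AR}, every immersed CMC sphere in $\SSS^3_\alpha$ is congruent to a rotational sphere $S_H$, $H\ge0$. These form a smooth family, in which $S_0$ is a great sphere; see \cite{TU}. We recall the computation of their areas. It includes the case $\alpha=0$ of $\SSS^2\times\R$, treated in \cite{Ped}.

Over the complement of a point of $\SSS^2$, the metric lifts to
\[
dr^2+\sin^2r\,d\theta^2+\big(dt+\sqrt\alpha\,(1-\cos r)\,d\theta\big)^2,\qquad t\in\R.
\]
For $H>0$, the sphere $S_H$ consists of two graphs $\pm t(r)$, on which
\[
\nu^{-2}=1+\alpha\tan^2\tfrac r2+t'^2,\qquad |\nu t'|=2H\tan\tfrac r2.
\]
Put $h=\sqrt{1+4H^2}$ and $s=\sqrt\varepsilon/h$. Eliminating $t'$ gives $1-\cos r=2(1-\nu^2)/(h^2-\varepsilon\nu^2)$. The area is therefore
\begin{equation}\label{area}
A=16\pi(h^2-\varepsilon)\int_0^1\frac{d\nu}{(h^2-\varepsilon\nu^2)^2}=\frac{8\pi}{\varepsilon}\,\phi(s),
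\end{equation}
where $\phi(s)=s^2+s(1-s^2)\artanh s$. Since $\phi(s)>s^2$, every CMC sphere in $M$ satisfies
\begin{equation}\label{spherebound}
(1+4H^2)A>8\pi.
\end{equation}
We shall also use
\begin{equation}\label{derivs}
\phi'(s)=3s+(1-3s^2)\artanh s,\qquad \big(\phi(s)/s\big)'=2(1-s\artanh s).
\end{equation}
Each of these changes sign exactly once on $(0,1)$, from positive to negative. For $\phi'$ this holds because $3s/(3s^2-1)$ is decreasing when $3s^2>1$.

Let $V(H)$ be the volume enclosed by the lift of $S_H$, extended continuously to $H=0$. It satisfies $dA=2H\,dV$. If $S_H$ is embedded in $M$, then so is the enclosed ball, and the mean convex side of $S_H$ has volume $V(H)$. For $H=0$ this happens only if $p=1$, and then $V(0)=m$.

We call the part of the family on which $\phi'(s)\ge0$ the \emph{main branch}. Along it, $V$ increases strictly with $s$, from $0$ to some value $V_{\max}$. Let $I_S(V)$ denote the area as a function of the volume on this branch.

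\begin{lemma}\label{lem:branch}
Every stable CMC sphere lies on the main branch. The function $G=I_S^2-I_T^2$ has derivative
\[
G'=4HA-2(m-V)
\]
on $(0,V_{\max}]$. This derivative is strictly increasing up to some point and strictly decreasing after it, where the second interval may be empty.
\end{lemma}

\begin{proof}
Let $f$ be the outward normal velocity of the family $S_H$ with respect to $H$. Then $(\Delta+P)f=-2$ and $\int f=V'(H)$. So $f$ is $Q$-orthogonal to the functions with integral zero, and $Q(f)=2V'(H)$. By \eqref{area}, $V'(H)$ is a negative multiple of $\phi'(s)$. If $S_H$ were stable with $\phi'(s)<0$, then $Q$ would be non-negative on all functions, contrary to $Q(1)<0$.

The formula for $G'$ follows from $dA=2H\,dV$. Differentiating it gives
\[
2HA\,G''=\frac{d(h^2A^2)}{dV}.
\]
Since $hA$ is a constant multiple of $\phi(s)/s$, the last claim follows from \eqref{derivs}.
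\end{proof}

\subsection{Comparison with the product}
Let $I_0$ be the isoperimetric profile of the Riemannian product $M_0=\SSS^2\times\R/\ell\Z$, which also has volume $2m$. Pedrosa and Ritor\'e \cite{PR} proved that every isoperimetric region of $M_0$ is one of the following:
\begin{itemize}
\item a ball bounded by a rotational CMC sphere, or its complement;
\item the product of a round disc with the circle, of boundary area $I_T(V)$;
\item the product of $\SSS^2$ with an interval, of boundary area $8\pi$.
\end{itemize}

\begin{lemma}\label{lem:steiner}
$I\ge I_0$.
\end{lemma}

\begin{proof}
This is Steiner symmetrization along the fibres, with the result placed in $M_0$. Take a smooth region in $M$ with boundary $\Sigma$, and let $u:\SSS^2\to[0,\ell]$ be the length of its intersection with each fibre. The horizontal lift of a vector field $X$ on $\SSS^2$ has divergence $(\Div X)\circ\Pi$. The divergence theorem therefore gives the inequality of measures
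\[
|Du|\le\Pi_*\big(\sqrt{1-\nu^2}\,dA\big).
\]
A fibre with $0<u<\ell$ meets $\Sigma$ at least twice, and the Jacobian of $\Pi|_\Sigma$ is $|\nu|$. So, if $\mu$ is the area measure of $\SSS^2$ restricted to $\{0<u<\ell\}$, then $2\mu\le\Pi_*(|\nu|\,dA)$.

The set $\{|t|<u/2\}\subset M_0$ has the same volume as the given region. Its perimeter is the total mass of the vector measure $(Du,2\mu)$. By the triangle inequality, this is at most the area of $\Sigma$.
\end{proof}

\begin{lemma}\label{lem:product}
If $I(V)<\min\{8\pi,I_T(V)\}$, then $I(V)<m^2/8\pi$ and $V\ne m$.
\end{lemma}

\begin{proof}
Define the increasing function $\psi(a)=\sqrt a\,(1-\sqrt{1-a})$ on $[0,1)$. We first show that a rotational CMC sphere in $\SSS^2\times\R$ of area $8\pi a<8\pi$ encloses volume at most $8\pi\psi(a)$.

Here $\varepsilon=1$ and $a=\phi(s)$, so
\[
1-a=(1-s^2)(1-s\artanh s)\le(1-s^2)^2.
\]
The condition $a<1$ thus defines an initial interval of the family, and $\phi'>0$ on this interval by \eqref{derivs}. With $c=\sqrt{1-a}\le1-s^2$, we have
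\[
\frac1{4H^2}=\frac{s^2}{1-s^2}\le\frac{1-c}{c}\le\frac{(1-c)(1+2c)^2}{4c^2(1+c)}=\psi'(a)^2.
\]
Integrating $dV=dA/2H$ proves the claim.

Now put $a=I(V)/8\pi$. By Lemma \ref{lem:steiner} and the list above, an isoperimetric region of volume $V$ in $M_0$ is bounded by a rotational sphere of area at most $8\pi a$. The enclosed ball has volume $8\pi b\in\{V,2m-V\}$, where $b\le\psi(a)$. Thus $(\sqrt a-b)^2\ge a(1-a)$, that is,
\[
a^2+b^2\ge2b\sqrt a.
\]
The assumption $I(V)<I_T(V)$ reads $a^2+b^2<2b\,m/8\pi$. Hence $\sqrt a<m/8\pi$, which is the first assertion. Finally $b\le\psi(a)<a$, so $8\pi b<I(V)<m$, and $V\neq m$.
\end{proof}

\section{The isoperimetric regions}\label{sec:iso}

\subsection{The profile}
We use the following standard facts about closed $3$-manifolds; see \cite{BP,Ros}. Isoperimetric regions exist for every volume, and their boundaries are smooth embedded stable CMC surfaces. If the volumes converge in $(0,2m)$, then a subsequence of the boundaries converges smoothly to the boundary of an isoperimetric region. The profile is continuous, and $I(V)=I(2m-V)$.

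Let $\Sigma$ bound an isoperimetric region of volume $V$. Let $A$ be its area and $H$ its mean curvature with respect to the inner normal. The parallel surfaces of $\Sigma$ give a smooth function $\tilde I\ge I$ near $V$, with
\begin{equation}\label{barrier}
\tilde I(V)=A=I(V),\qquad \tilde I'(V)=2H,\qquad \tilde I''(V)=-A^{-2}\int_\Sigma P.
\end{equation}
As $P$ has a positive lower bound, $I$ is strictly concave. Its one-sided derivatives satisfy $I'_+(V)\le2H\le I'_-(V)$, and $I'_+>0$ on $(0,m)$. The surface $\Sigma$ is connected, since each component contributes a negative direction to $Q$. If it has genus $g$, then \eqref{potential} gives
\begin{equation}\label{intP}
\int_\Sigma P=(1+4H^2)A+\varepsilon\int_\Sigma\nu^2+8\pi(g-1).
\end{equation}

\subsection{Surfaces of higher genus}
\begin{proposition}\label{prop:genus}
No isoperimetric region of $M$ has a boundary of genus $g\ge2$.
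\end{proposition}

\begin{proof}
Suppose that $\Sigma$ is such a boundary, with area $A_1$, mean curvature $H_1$ and enclosed volume $V_1$. Passing to the complement if necessary, we may assume that $V_1\le m$ and $H_1\ge0$.

We begin with an area bound, as in \cite{RR,HPRR}. The Yang--Yau inequality \cite{YY,EI} states that, on a closed orientable surface of genus $g$, the first non-zero eigenvalue of the Laplacian times the area is at most $8\pi\lfloor(g+3)/2\rfloor$. By \eqref{indexone}, this eigenvalue is at least $1$ for the induced metric multiplied by $P$. So $\int P\le8\pi\lfloor(g+3)/2\rfloor\le8\pi g$. Also $\nu\not\equiv0$, since $\Sigma$ carries no unit tangent field. Hence \eqref{intP} gives
\begin{equation}\label{small}
(1+4H_1^2)A_1<8\pi.
\end{equation}

We claim that
\begin{equation}\label{half}
I(m)^2\le(1+4H_1^2)A_1^2.
\end{equation}
This is clear if $V_1=m$. Otherwise consider the right-continuous function $\omega=I\,(1+I_+'^2)$, which satisfies $\omega(V_1)<8\pi$. Let $[V_1,V_2)$ be the largest interval in $[V_1,m)$, starting at $V_1$, on which $\omega<8\pi$.

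At almost every point of this interval $I$ is twice differentiable. By \eqref{spherebound}, the minimizers at such a point have positive genus, so \eqref{barrier} and \eqref{intP} give $II''\le-(1+I'^2)$. Since $I$ is concave, it follows that $(I^2)''\le-2$ on $(V_1,V_2)$ in the sense of distributions. As $(I^2)'>0$, the function
\[
I\omega=I^2+\tfrac14\big((I^2)'_+\big)^2
\]
is non-increasing on $[V_1,V_2)$, and hence so is $\omega$. If $V_2<m$, then $\omega(V_2)\le\omega(V_1)<8\pi$, because $I'_+$ can only jump downwards. By right-continuity this contradicts the choice of $V_2$. So $V_2=m$, and the monotonicity of $I\omega$ proves \eqref{half}.

By \eqref{small} and \eqref{half}, $I(m)^2<8\pi A_1\le8\pi I(m)$. Thus $I(m)<8\pi$, and Lemma \ref{lem:product} shows that $I(m)=I_T(m)=m$. Therefore
\[
m^2/8\pi<I(V_1)<8\pi.
\]
These inequalities persist near $V_1$, so Lemma \ref{lem:product} gives $I=I_T$ in a neighbourhood of $V_1$. Now $I_TI_T''=-(1+I_T'^2)$, and \eqref{barrier} yields $\int P\le(1+4H_1^2)A_1$. This contradicts \eqref{intP}.
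\end{proof}

\subsection{Proof of Theorem \ref{thmA}}
By Proposition \ref{prop:genus}, an isoperimetric boundary has genus $0$ or $1$. In the first case it lifts to $\SSS^3_\alpha$ and is a rotational sphere \cite{AR}, which lies on the main branch by Lemma \ref{lem:branch}. In the second case it is a Hopf torus, by Theorem \ref{thm:tori}. This proves the first assertion.

For $V\le m$, a region bounded by a sphere is its mean convex side, after passing to the complement if necessary when $V=m$. So $V$ determines the sphere up to congruence, and $I(V)=I_S(V)$.

For small $V$ we have $I(V)=O(V^{2/3})$, and so $I(V)<I_T(V)$. Let $V_*\le m$ be the largest number such that $I<I_T$ on $(0,V_*)$. The minimizers on that interval are bounded by spheres. By compactness there is also such a minimizer at $V_*$. If $V_*<m$, then $I(V_*)=I_T(V_*)$. This proves items (1) and (3).

For item (2), let $V^*$ be the largest volume in $(0,m]$ at which some minimizer is bounded by a sphere. It exists by compactness. Suppose that $V^*>V_*$. The function $G$ of Lemma \ref{lem:branch} is negative on $(0,V_*)$, vanishes at $V_*$, and satisfies $G(V^*)\le0$. Thus $G'(V_*)\ge0$, and $G'\le0$ at some point of $(V_*,V^*)$. By Lemma \ref{lem:branch}, it follows that $G'(V^*)<0$.

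If $V^*=m$, this contradicts $G'(m)=4HA\ge0$. If $V^*<m$, then $I=I_T$ on $[V^*,m]$. The sphere at $V^*$ then has area $I_T(V^*)$ and satisfies $2H\ge I'_+(V^*)=I_T'(V^*)$, so again $G'(V^*)\ge0$. Hence $V^*=V_*$, which proves item (2).

Finally, $\alpha<p^2/\pi^2$ means that $m<8\pi$. Then $I\le m<8\pi$, and Lemma \ref{lem:product} gives $I(m)=m>m^2/8\pi$. By the same lemma, $I=I_T$ near $m$. So $V_*<m$. \qed

\begin{remark}
For $p=1$, Theorem \ref{thmA} shows that $V_*=m$ whenever the great sphere has smaller area than the minimal Hopf torus. Numerically, by \eqref{area}, the two areas agree at $\alpha\approx0.166$. For general $p$, letting $\alpha\to1$ gives the isoperimetric profile of the round lens space $L(p,1)$. For $p=2$ this is due to Ritor\'e and Ros \cite{RR}, and for $p=3$ and for large $p$ to Viana \cite{Via}.
\end{remark}

\end{document}
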